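\documentclass{amsart}

\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prb}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{re}[thm]{Remark}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cha}{\operatorname{char}}
\newcommand{\SSC}{\mathrm{SSC}}
\newcommand{\PC}{\mathrm{PC}}

\begin{document}

\title[Weights of bases]{Weights of bases: the Schrijver--Seymour
conjecture for linear matroids, and the proximity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Label the elements of a matroid by an abelian group, and call the sum of
the labels in a basis its weight. In 1990 Schrijver and Seymour
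conjectured a lower bound on the number of distinct weights that
generalises Kneser's addition theorem. We prove their bound for all
abelian groups and all matroids representable in characteristic zero, in
particular for spanning trees of graphs, and also for all cyclic groups
and all representable matroids. For arbitrary matroids we do not obtain
this bound, but we prove the related {\em proximity conjecture} in full:
if some basis avoids a set $F$ of forbidden weights, then such a basis
can be found within distance $|F|$ of any given basis.
\end{abstract}

\maketitle

\section{Background}

Let $M$ be a matroid of rank $r$ on a finite set $E$, let $G$ be an
abelian group, and let $w:E \to G$ be any map. The {\em weight} of a
subset $B \subseteq E$ is $w(B):=\sum_{e \in B} w(e)$, and $w(M)$ denotes
the set of weights of the bases of $M$. The {\em stabiliser} of a finite
non-empty set $S \subseteq G$ is the finite subgroup
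$\{h \in G \mid h+S=S\}$, and $S$ is {\em aperiodic} if its stabiliser is
zero. Our main subject is a conjecture from \cite{Schrijver90}.

\begin{conj}[Schrijver and Seymour, $\SSC(M,G)$]
For every $w:E \to G$, if $H$ is the stabiliser of $w(M)$, then
\[ |w(M)| \geq |H| \Bigl( 1-r+\sum_{Q \in G/H} \rk w^{-1}(Q) \Bigr). \]
\end{conj}

If $M$ is a direct sum of $r$ matroids of rank one, then $w(M)$ is a
sumset $D_1+\cdots+D_r$, and $\SSC$ is Kneser's theorem \cite{Kneser53}.
For uniform matroids it implies the Erd\H{o}s--Ginzburg--Ziv theorem, and
for graphic matroids it is a statement about the weights of spanning
trees. Schrijver and Seymour proved the conjecture for groups of prime
order. DeVos, Goddyn and Mohar \cite{DeVos09} proved it, for all $G$, for
matroids obtained from uniform matroids by adding parallel elements. They
also proved it for all $M$ when $G$ is cyclic of prime power order or has
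order a product of two primes. To our knowledge, for general $G$, and
even for general cyclic $G$, the conjecture has remained open for graphs.

A second conjecture asks how far one has to walk from a given basis to
find a basis of a desired weight. It was formulated by H\"orsch, Imolay,
Mizutani, Oki and Schwarcz \cite{Horsch24}. The case where $G$ is finite
and a single weight is allowed is due to Liu and Xu \cite{Liu24}.

\begin{conj}[Proximity conjecture, $\PC(M,G)$]
Let $w:E \to G$, let $F \subseteq G$ be finite, and let $A$ be a basis of
$M$. If some basis has weight outside $F$, then some basis $B$ with
$|A \setminus B| \leq |F|$ has weight outside $F$.
\end{conj}

Liu and Xu showed that their case of $\PC$ would follow from $\SSC$. For
finite $G$, a distance bound polynomial in $|G|$ is proved in
\cite{Eisenbrand24}. The conjecture itself is known for strongly base
orderable matroids \cite{Horsch24}, for sparse paving matroids, and for
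$|F| \leq 4$ \cite{Garamvolgyi25}.

\section{One vector at a time, main results}

A natural way to produce many weights is to build a basis one element at
a time, and to record at each step which labels could have been used.
This yields a sumset $D_1+\cdots+D_r$ inside $w(M)$, to which one hopes
to apply Kneser's theorem. But an early choice can spoil the outcome.
Take $G=\ZZ/4$ and a triangle with one side doubled. Label the two
parallel edges by $0$ and $2$, and the other edges by $1$ and $3$. Then
$w(M)=\{0,1,3\}$ is aperiodic and meets the conjectured bound exactly. If
we commit to the doubled side first, however, we see only
$\{0,2\}+\{1,3\}=\{1,3\}$. This set is too small, and it has a period
that $w(M)$ does not have. In a large matroid different sequences of
choices may create different periods, and it is unclear how to steer
clear of all of them.

Bollen and Draisma \cite{Bollen15} met a similar difficulty in their
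online version of Rota's basis conjecture, and their remedy resembles ours.
They make no attempt to describe the good partial solutions in matroidal
terms. They record a partial solution by wedge products of the vectors
chosen so far, and confine the positions from which one cannot continue
to the zero set of a polynomial. The whole problem is then whether that
polynomial is identically zero. In their setting this depends on the
Alon--Tarsi conjecture.

In our setting the labels become scalars in a field extension, and we
choose $r-1$ vectors $u_1,\ldots,u_{r-1}$ from the {\em span} of the
labelled vectors. We call the position $u_1 \wedge \cdots \wedge u_{r-1}$
good if the possible last vectors already account for the conjectured
number of weights. Bad positions lie in the zero set of a minor of a
polynomial matrix, and differentiation shows that if all these minors
vanish identically, then $w(M)$ itself has a period. This gives our
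first result.

\begin{thm} \label{thm:Linear}
Let $M$ be representable over a field $K$. Suppose that $\cha K=0$, or
that $\cha K=p>0$ and $G$ has no subgroup isomorphic to $(\ZZ/p)^2$. Then
$\SSC(M,G)$ holds.
\end{thm}

The theorem covers all abelian groups for regular and transversal
matroids, and for the matroids treated in \cite{DeVos09}. It also covers
all representable matroids when $G$ is cyclic. For graphs it reads as
follows.

\begin{cor}
Label the edges of a connected graph on $n$ vertices by an abelian group
$G$, and let $H$ be the stabiliser of the set of weights of spanning
trees. For $Q \in G/H$ let $\kappa(Q)$ be the number of components of the
spanning subgraph formed by the edges with label in $Q$. Then the
spanning trees have at least $|H|\bigl(2-n+\sum_Q (n-\kappa(Q))\bigr)$
distinct weights.
\end{cor}

In a general matroid there are no linear combinations to choose from, and
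only the sumsets above remain. They turn out to suffice for $\PC$,
because in a minimal counterexample to that conjecture periods do no
harm. We can even allow costs. Given $c:E \to \RR$, the {\em cost} of a
set is the sum of the costs of its elements.

\begin{thm} \label{thm:Prox}
Let $M$ be any matroid, $G$ any abelian group, $w:E \to G$, $c:E \to \RR$,
and $F \subseteq G$ finite. Let $A$ be a cheapest basis of $M$. If there
are bases with weight outside $F$, then among the cheapest of these there
is a basis $B$ with $|A \setminus B| \leq |F|$. In particular, taking
$c=0$, $\PC(M,G)$ holds for all $M$ and $G$.
\end{thm}

So $\PC$ is settled, while $\SSC$ is proved only under the hypothesis of
Theorem~\ref{thm:Linear}. The two theorems are proved in
Sections~\ref{sec:Linear} and~\ref{sec:Arbitrary}, independently of each
other, and Section~\ref{sec:Open} describes what remains of $\SSC$.

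\section{Linear matroids} \label{sec:Linear}

We derive Theorem~\ref{thm:Linear} from a statement about determinants
over a field extension. The idea of replacing sumsets by products of
subspaces of a field comes from Hou, Leung and Xiang \cite{Hou02}, whose
linear version of Kneser's theorem corresponds to the case
$U=U_1 \oplus U_2 \subseteq L^2$ below. Exterior powers have been used in
additive problems before; see for instance \cite{Feng11}. Recall that an
extension $L/k$ is {\em simple} if $L=k(\alpha)$ for some $\alpha$.

\begin{prop} \label{prop:Det}
Let $k$ be an infinite field, $L/k$ a finite simple extension, and
$r \geq 1$. Let $U \subseteq L^r$ be a $k$-subspace of dimension $N$ that
spans $L^r$ over $L$, and let $W \subseteq L$ be the $k$-span of all
$\det(u_1,\ldots,u_r)$ with $u_1,\ldots,u_r \in U$. Suppose that every
$\lambda \in L$ with $\lambda W \subseteq W$ lies in $k$. Then there is a
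non-zero polynomial function on $U^{r-1}$ such that, for all
$(u_1,\ldots,u_{r-1})$ outside its zero set, the $k$-linear map
\[ U \to W, \quad y \mapsto \det(u_1,\ldots,u_{r-1},y) \]
has rank at least $N-r+1$. In particular, $\dim_k W \geq N-r+1$.
\end{prop}

We will adjoin a finite tuple $z$ of indeterminates, and write
$k':=k(z)$ and $L':=L(z)$. Any $k$-basis of $L$ is a $k'$-basis of $L'$.
Indeed, it is independent over $k'$, as one sees by clearing denominators
and comparing coefficients. Its $k'$-span is a finite-dimensional
$k'$-subalgebra of $L'$, hence a field, and this field contains $L$ and
$z$. Simplicity enters only through the following standard fact.

\begin{lem} \label{lem:Constant}
If $L/k$ is finite and simple, then every field $P$ with
$k' \subseteq P \subseteq L'$ is generated over $k'$ by $P \cap L$.
\end{lem}

\begin{proof}
Write $L=k(\alpha)$, so that $L'=k'(\alpha)$. Let $h$ be the minimal
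polynomial of $\alpha$ over $P$. It divides the minimal polynomial of
$\alpha$ over $k$, so its coefficients are algebraic over $k$. They lie
in $L(z)$, in which $L$ is algebraically closed, and therefore they lie
in $P \cap L$. Let $P_0 \subseteq P$ be the field that they generate over
$k'$. Then $[L':P_0] \leq \deg h=[L':P]$, so $P_0=P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Det}.]
Fix a $k$-basis $f_1,\ldots,f_N$ of $U$, let $z$ consist of
indeterminates $z_{ij}$ for $1 \leq i \leq r-1$ and $1 \leq j \leq N$,
and set
\[ u_i:=\sum_{j=1}^N z_{ij} f_j \in (L')^r. \]
Let $U'$ and $W'$ be the $k'$-spans of $U$ and $W$. Their dimensions over
$k'$ are those of $U$ and $W$ over $k$. Consider the $L'$-linear form
\[ \phi:(L')^r \to L', \quad \phi(y):=\det(u_1,\ldots,u_{r-1},y), \]
and put $I:=\phi(U') \subseteq W'$. With respect to the $f_j$ and a
$k$-basis of $W$, the map $\phi:U' \to W'$ has a matrix with entries in
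$k[z]$. It suffices to prove that $\dim_{k'} I=N-r+1$, for then this
matrix has a non-zero minor of that size, which is the required
polynomial.

By multilinearity,
\begin{equation} \label{eq:Expand}
\phi(f_j)=\sum_{j_1,\ldots,j_{r-1}} z_{1j_1} \cdots z_{r-1,j_{r-1}}
\det(f_{j_1},\ldots,f_{j_{r-1}},f_j).
\end{equation}
So the coefficients of the polynomials $\phi(f_1),\ldots,\phi(f_N) \in
L[z]$ span $W$ over $k$. Since $U$ spans $L^r$, the space $W$ is non-zero,
and hence so is $\phi$. It follows that $u_1,\ldots,u_{r-1}$ are linearly
independent over $L'$ and that their $L'$-span is $\ker \phi$.

We first claim that
\[ P:=\{\lambda \in L' \mid \lambda I \subseteq I\} \]
equals $k'$. It is a $k'$-subalgebra of $L'$ of finite dimension, hence a
field. By Lemma~\ref{lem:Constant} it is enough to show that every
$\lambda \in P \cap L$ lies in $k$. Let $\psi:L \to k$ be any $k$-linear
map that vanishes on $W$. Its $k'$-linear extension $L' \to k'$ vanishes
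on $W'$, and acts on $L[z]$ coefficient by coefficient. As
$\lambda \phi(f_j) \in I \subseteq W'$, we find that $\psi$ kills every
coefficient of $\lambda \phi(f_j)$. By \eqref{eq:Expand} these
coefficients, for all $j$ together, span $\lambda W$. Since $\psi$ was
arbitrary, $\lambda W \subseteq W$, and so $\lambda \in k$ by assumption.
This proves the claim.

Now let $y \in U' \cap \ker \phi$, and write
\[ y=\lambda_1 u_1+\cdots+\lambda_{r-1} u_{r-1}
\quad \text{with } \lambda_1,\ldots,\lambda_{r-1} \in L'. \]
Fix $i$ and $j$, and let $\partial$ be the derivation
$\partial/\partial z_{ij}$ of $L'=L(z)$, applied to vectors coordinate by
coordinate. It maps $k'$ into $k'$ and kills $f_1,\ldots,f_N$, so it maps
$U'$ into $U'$. Moreover $\partial u_i=f_j$, and $\partial u_l=0$ for
$l \neq i$. Hence
\[ \partial y=\lambda_i f_j+\sum_{l=1}^{r-1} (\partial \lambda_l) u_l
\in U'. \]
Applying $\phi$, which kills every $u_l$, we obtain
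\[ \lambda_i \, \phi(f_j)=\phi(\partial y) \in I. \]
This holds for all $j$, and the $\phi(f_j)$ span $I$ over $k'$. Thus
$\lambda_i \in P=k'$ for each $i$. So $U' \cap \ker \phi$ is the
$k'$-span of $u_1,\ldots,u_{r-1}$, which has dimension $r-1$, and
$\dim_{k'} I=N-(r-1)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Linear}.]
The case $r=0$ is trivial, so let $r \geq 1$. Write $S:=w(M)$.

We begin with three reductions. First, $S$ and its stabiliser $H$ lie in
the subgroup generated by $w(E)$, so we may assume that $G$ is finitely
generated. If $\cha K=p>0$, the hypothesis then says that the torsion
subgroup of $G$ has a cyclic Sylow $p$-subgroup. Second, $H$ is finite,
so this property passes to $G/H$. The image of $S$ in $G/H$ is aperiodic
and has $|S|/|H|$ elements. We may therefore assume that $H=0$, and what
we have to prove is
\begin{equation} \label{eq:Goal}
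|S| \geq N-r+1, \quad \text{where } N:=\sum_{g \in G} \rk w^{-1}(g).
\end{equation}
Third, write $G=T \times \ZZ^m$ with $T$ finite. For a sufficiently large
prime $q \neq \cha K$, the reduction map $\rho:G \to T \times (\ZZ/q)^m$
is injective on the finite set $w(E) \cup (S+S-S)$, which contains $S$.
So replacing $w$ by $\rho \circ w$ changes neither $N$ nor $|S|$. Any
period of $\rho(S)$ has the form $\rho(s-s')$ with $s,s' \in S$, and
injectivity on $S+S-S$ then gives $s-s'+S \subseteq S$, so that $s=s'$.
Thus $\rho(S)$ is aperiodic, and we may assume that $G$ is finite.

We can now write $G=\ZZ/n_1 \times \cdots \times \ZZ/n_d$, where
$d \geq 1$ and $n_2,\ldots,n_d$ are non-zero in $K$. Take indeterminates
$t_1,\ldots,t_d$ and set
\[ L:=K(t_1,\ldots,t_d), \qquad k:=K(t_1^{n_1},\ldots,t_d^{n_d}). \]
Then $k$ is infinite and $L=k(t_1,\ldots,t_d)$ is finite over $k$, with
$t_2,\ldots,t_d$ separable. The primitive element theorem allows one
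generator to be inseparable \cite[\S 6.10]{Waerden91}, so $L/k$ is
simple. For $g=(g_1,\ldots,g_d) \in G$, with $0 \leq g_i<n_i$, let
$\tau_g:=t_1^{g_1} \cdots t_d^{g_d}$. These monomials form a $k$-basis of
$L$, and $\tau_g \tau_h$ is a non-zero $k$-multiple of $\tau_{g+h}$.

Let vectors $v_e \in K^r$, $e \in E$, represent $M$, and let
$U \subseteq L^r$ be the $k$-span of the vectors $\tau_{w(e)} v_e$. Then
$U$ spans $L^r$ over $L$. From $L^r=\bigoplus_g \tau_g k^r$ we get
\[ U=\bigoplus_{g \in G} \tau_g \langle v_e \mid w(e)=g \rangle_k,
\quad \text{so that } \dim_k U=N. \]
The determinant of $r$ of the vectors $\tau_{w(e)} v_e$ is a non-zero
$k$-multiple of $\tau_{w(B)}$ if their indices form a basis $B$ of $M$,
and is zero otherwise. Hence the space $W$ of
Proposition~\ref{prop:Det} is
\[ W=\bigoplus_{s \in S} k \tau_s, \quad \text{so that } \dim_k W=|S|. \]
Finally, suppose that $\lambda=\sum_g a_g \tau_g$, with all $a_g \in k$,
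satisfies $\lambda W \subseteq W$, and let $a_g \neq 0$. For each
$s \in S$, the element $\lambda \tau_s \in W$ has a non-zero coefficient
at $\tau_{g+s}$. So $g+S \subseteq S$, and $g=0$ because $S$ is
aperiodic. Thus $\lambda \in k$. Proposition~\ref{prop:Det} now applies
and yields \eqref{eq:Goal}.
\end{proof}

\begin{re} \label{re:Insep}
Without simplicity the polynomial of Proposition~\ref{prop:Det} need not
exist. Take $\cha K=2$ and $G=(\ZZ/2)^3$, with $L$ and $k$ as above, and
let $U=D \oplus D \subseteq L^2$, where
$D=\langle 1,t_1,t_2,t_3 \rangle_k$. Then $N-r+1=7$, and $W$ is spanned
by the seven monomials $\tau_g$ other than $t_1t_2t_3$, so only scalars
from $k$ stabilise it. But all squares in $L$ lie in $k$. For
$k$-independent $a,b \in D$, the kernel of $y \mapsto \det((a,b),y)$ on
$U$ therefore contains both $(a,b)$ and $ab \cdot (a,b)=(a^2b,ab^2)$, and
the map has rank at most $6$. The period $ab$ now moves with the
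position, which is what Lemma~\ref{lem:Constant} excludes.
\end{re}

Theorem~\ref{thm:Linear} gives a Hall-type sufficient condition for all
weights to occur.

\begin{prop}
Let $M$ and $G$ be as in Theorem~\ref{thm:Linear}, with $G$ finite. If
\[ \sum_{Q \in G/H} \rk w^{-1}(Q) \geq r+[G:H]-1 \]
for every subgroup $H$ of $G$, then every element of $G$ is the weight of
a basis.
\end{prop}

\begin{proof}
Take for $H$ the stabiliser of $w(M)$. Then
$|w(M)| \geq |H| \cdot [G:H]=|G|$.
\end{proof}

\section{Arbitrary matroids} \label{sec:Arbitrary}

We turn to Theorem~\ref{thm:Prox}. The generic vectors of the previous
section are now replaced by the elements of an ordered basis
$b_1,\ldots,b_r$ of $M$, which we adjoin one at a time. For
$X \subseteq E$ we record the steps at which the closure does not grow:
\[ J(X):=\{ i \mid b_i \in \cl(X \cup \{b_1,\ldots,b_{i-1}\}) \}. \]
Clearly $X \subseteq Y$ implies $J(X) \subseteq J(Y)$, and
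$i \in J(\{b_i\})$. The rank rises from $\rk X$ to $r$, by one at each
step outside $J(X)$, so
\begin{equation} \label{eq:Rank}
|J(X)|=\rk X.
\end{equation}

We use two classical results. Rado's theorem \cite{Rado42} says that sets
$X_1,\ldots,X_r \subseteq E$ have distinct representatives forming an
independent set if and only if $\rk \bigcup_{i \in I} X_i \geq |I|$ for
all $I \subseteq \{1,\ldots,r\}$. The Kemperman--Scherk theorem
\cite{Kemperman56,Scherk55} says that finite sets $D,D'$ in an abelian
group satisfy $|D+D'| \geq |D|+|D'|-1$ if some element can be written in
exactly one way as $d+d'$ with $d \in D$ and $d' \in D'$.

\begin{lem} \label{lem:Rado}
If $X_1,\ldots,X_r \subseteq E$ satisfy $i \in J(X_i)$ for all $i$, then
there are $x_i \in X_i$ such that $\{x_1,\ldots,x_r\}$ is a basis.
\end{lem}

\begin{proof}
We have $I \subseteq J(\bigcup_{i \in I} X_i)$ for every $I$, so
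\eqref{eq:Rank} gives Rado's condition.
\end{proof}

\begin{lem} \label{lem:KS}
Let $D_1,\ldots,D_r \subseteq G$ be finite. If some element of $G$ can be
written in exactly one way as $d_1+\cdots+d_r$ with $d_i \in D_i$, then
$|D_1+\cdots+D_r| \geq 1+\sum_i (|D_i|-1)$.
\end{lem}

\begin{proof}
For each $j \geq 2$, the partial sum $d_1+\cdots+d_j$ has exactly one
representation in $(D_1+\cdots+D_{j-1})+D_j$. Apply the Kemperman--Scherk
theorem for $j=2,\ldots,r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Prox}.]
Among the cheapest bases with weight outside $F$, choose $B$ with
$|A \setminus B|$ minimal. Restrict $M$ to $A \cup B$, contract
$A \cap B$, and translate $F$ by $-w(A \cap B)$. In this minor
$A \setminus B$ is still a cheapest basis. So we may assume that $E$ is
the disjoint union of $A$ and $B$, and we must show that $r \leq |F|$; we
may take $r \geq 1$. Every basis other than $B$ is closer to $A$ than $B$
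is. By the choice of $B$, therefore,
\begin{equation} \label{eq:Minimal}
\text{every basis $B' \neq B$ with $c(B') \leq c(B)$ has $w(B') \in F$.}
\end{equation}
Order $B$ so that $c(b_1) \leq \cdots \leq c(b_r)$, and define $J$ with
respect to this ordering.

Also fix a linear order on $A$ along which $c$ is non-decreasing. For
$a \in A$, let $X(a)$ consist of $a$ and all earlier elements of $A$ with
the same label as $a$, and put $X^-(a):=X(a) \setminus \{a\}$. Both sets
are independent, so by \eqref{eq:Rank} the set
$J(X(a)) \setminus J(X^-(a))$ has exactly one element, which we call
$\ell(a)$. If $a'$ precedes $a$ and has the same label, then
$\ell(a') \in J(X^-(a))$. Hence distinct elements of $A$ with the same
label have distinct values of $\ell$.

We claim that
\begin{equation} \label{eq:Cheaper}
c(a) \leq c(b_{\ell(a)}) \quad \text{for all } a \in A.
\end{equation}
Write $i:=\ell(a)$ and $Y:=X^-(a) \cup \{b_1,\ldots,b_{i-1}\}$. Then $b_i$
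lies in $\cl(Y \cup \{a\})$ but not in $\cl(Y)$, so
$a \in \cl(Y \cup \{b_i\})$. Suppose that $c(b_i)<c(a)$. Since $A$ is a
cheapest basis, every $b \in B$ is spanned by the elements of $A$ of cost
at most $c(b)$. So $b_1,\ldots,b_i$ all lie in $\cl(A \setminus \{a\})$,
as does $X^-(a)$. This gives $a \in \cl(A \setminus \{a\})$, which is
absurd, and \eqref{eq:Cheaper} follows.

Now put $E_i:=\{b_i\} \cup \ell^{-1}(i)$, so that $E_1,\ldots,E_r$
partition $E$. Pick any $s_i \in E_i$ for $i=1,\ldots,r$, and set
$X_i:=\{b_i\}$ if $s_i=b_i$ and $X_i:=X(s_i)$ otherwise. Then
$i \in J(X_i)$, so Lemma~\ref{lem:Rado} yields a basis
$B'=\{x_1,\ldots,x_r\}$ with $x_i \in X_i$. By construction and
\eqref{eq:Cheaper},
\[ w(x_i)=w(s_i) \quad \text{and} \quad c(x_i) \leq c(s_i) \leq c(b_i). \]
If some $s_i$ lies in $A$, then so does $x_i$, and $B' \neq B$. From
\eqref{eq:Minimal} we conclude that
\begin{equation} \label{eq:Select}
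w(s_1)+\cdots+w(s_r) \in F \quad \text{whenever }
(s_1,\ldots,s_r) \neq (b_1,\ldots,b_r).
\end{equation}

Recall that $w(B) \notin F$. Applying \eqref{eq:Select} to selections
that differ from $(b_1,\ldots,b_r)$ in one place, we see that no element
of $\ell^{-1}(i)$ has the label $w(b_i)$. The elements of $\ell^{-1}(i)$
have distinct labels, as noted above. So the set $D_i$ of labels
occurring in $E_i$ has $|E_i|$ elements, and $\sum_i (|D_i|-1)=r$. By
\eqref{eq:Select}, $w(B)$ has exactly one representation in
$D_1+\cdots+D_r$, and all other elements of this sumset lie in $F$.
Lemma~\ref{lem:KS} now gives $|F|+1 \geq r+1$.
\end{proof}

\begin{re}
The bound $|F|$ cannot be lowered. Let $M$ be the uniform matroid of rank
$r$ on the disjoint union of two $r$-sets $A$ and $B$, let $w$ be $0$ on
$A$ and $1 \in \ZZ$ on $B$, and let $F=\{0,\ldots,r-1\}$. Then $B$ is the
only basis with weight outside $F$. Note also that
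Theorem~\ref{thm:Prox} gives an algorithm. To find a cheapest basis with
weight outside $F$, compute a cheapest basis greedily and inspect the
bases within distance $|F|$ of it. For fixed $|F|$ this takes
polynomially many independence queries and group operations, whatever $G$
is.
\end{re}

The same two lemmas prove inequality \eqref{eq:Goal} for all matroids
under a uniqueness assumption.

\begin{prop}
Let $M$ and $G$ be arbitrary. If some basis $B$ is the only basis of its
weight, then $|w(M)| \geq 1-r+\sum_{g \in G} \rk w^{-1}(g)$.
\end{prop}

\begin{proof}
Order $B$ in any manner, and put $Y_g:=w^{-1}(g) \setminus B$. At step $i$
we allow as $X_i$ either $\{b_i\}$ or any $Y_g$ with $i \in J(Y_g)$. Let
$D_i$ be the set of the corresponding labels. By Lemma~\ref{lem:Rado},
every selection yields a basis whose weight is the sum of the selected
labels, and this basis differs from $B$ unless $X_i=\{b_i\}$ for all $i$.
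So only that one selection has sum $w(B)$. In particular, the options at
any one step have distinct labels, and \eqref{eq:Rank} gives
\[ \sum_i (|D_i|-1)=\sum_g \rk Y_g \geq \sum_g \rk w^{-1}(g)-r. \]
Now apply Lemma~\ref{lem:KS} to $D_1+\cdots+D_r \subseteq w(M)$.
\end{proof}

\section{Further remarks} \label{sec:Open}

Two parts of $\SSC$ are beyond the arguments above.

First, there are the matroids that are representable only in
characteristics $p$ for which $G$ contains $(\ZZ/p)^2$. The conjectured
bound is attained in this range. Let $G=\FF_p^r$, let $E$ consist of the
non-zero vectors of $G$, each labelled by itself, and add $r-1$ generic
vectors over an extension field, each labelled by $0$. No non-empty
independent subset of $G$ has sum zero, while every non-zero vector forms
a basis with the generic ones. So $w(M)=G \setminus \{0\}$ has $p^r-1$
elements, which is exactly the bound. Remark~\ref{re:Insep} shows that in
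this range a single position $u_1 \wedge \cdots \wedge u_{r-1}$ need not
see enough weights. On the other hand, Bachoc, Serra and Z\'emor
\cite{Bachoc18} removed the separability hypothesis from the theorem of
\cite{Hou02}. A positive answer to the following question would, by the
proof of Theorem~\ref{thm:Linear}, give $\SSC$ for all representable
matroids.

\begin{prb}
Does the inequality $\dim_k W \geq N-r+1$ of Proposition~\ref{prop:Det}
hold for every finite extension $L/k$, simple or not?
\end{prb}

Second, there are the non-representable matroids. For these one can still
write down an alternating form supported on the bases, but it is not a
determinant. Our proof needs the kernel of $\phi$ to be the $L'$-span of
$u_1,\ldots,u_{r-1}$, since that is where the multipliers $\lambda_i$ come
from, and we know no substitute for this. Theorem~\ref{thm:Linear} does
narrow the search for a counterexample to $\SSC$: its matroid cannot be
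representable in characteristic zero, and if its group is cyclic, then
its matroid cannot be representable over any field.

\end{document}
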